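\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Localized states of the kicked oscillator]
{Localized states of the kicked oscillator at quasicrystalline resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the quantum kicked harmonic oscillator at a resonance of order $q$.
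For $q\in\{1,2,3,4,6\}$, a translation symmetry of the phase plane rules out
eigenvalues of finite multiplicity. For the other values of $q$, numerical work
from 1992 pointed to localization at weak kicks. We prove that for every such
$q$ the Floquet operator has a simple eigenvalue with an exponentially localized
eigenfunction, for kick strengths below $\pi/q$ and all sufficiently small values
of the effective Planck constant. There is no exceptional set of parameters, and
the oscillator ground state stays trapped for all times. The result follows from
a theorem on ground states of quasi-periodic Weyl operators, which also gives a
simple eigenvalue for Landau Hamiltonians with quasi-periodic potentials in strong
fields.
\end{abstract}

\maketitle

\section{Introduction}

The kicked harmonic oscillator is a standard model of quantum chaos
\cite{brz,gcz}. Its evolution from one kick to the next is the unitary operator
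\begin{equation}\label{e:F}
  F=e^{-i\alpha(X^2+D^2)/2}\,e^{-iK\cos(\eta X)}
\end{equation}
on $L^2(\R)$, where $Xf(t)=tf(t)$ and $Df=-if'$. Here $K$ is the kick strength and
$\eta^2$ is the effective Planck constant. We are concerned with the resonances
$\alpha=2\pi p/q$, where $p$ and $q\ge1$ are coprime integers. The classical
dynamics then produces Zaslavsky's stochastic web \cite{zsuc}, which is periodic
for $q\in\{3,4,6\}$ and has the symmetry of a quasicrystal for $q=5$ and $q\ge7$.
Periodicity has the following known consequence (cf.\ \cite{br}; a proof is given
in the appendix).

\begin{thm}\label{t:crystal}
If $q\in\{1,2,3,4,6\}$, then every eigenvalue of $F$ has infinite multiplicity.
\end{thm}

The quasicrystalline case was studied numerically by Shepelyansky and Sire
\cite{ss}, whose results point to localization for weak kicks and to diffusion for
strong ones. This raises the question whether localized quasi-energy states really
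exist, or whether every state eventually escapes by tunneling. To our knowledge,
no eigenfunction was known for any such $q$ and any $K\ne0$. The difficulty is that
each region of the phase plane recurs infinitely often, to arbitrary accuracy, so
a trapped state is almost resonant with infinitely many others. Moreover, the
frequencies of the quasicrystal are fixed by $q$ and cannot be varied to avoid
resonances.

Our main result shows that localized states exist at every quasicrystalline
resonance. Let $g(t)=\pi^{-1/4}e^{-t^2/2}$ be the ground state of the oscillator,
and write $Z=(X,D)$. We call $f\in L^2(\R)$ \emph{exponentially localized} if it
lies in the domain of $e^{v\cdot Z}$ for all $v$ near $0\in\R^2$.

\begin{thm}\label{t:main}
Let $q\notin\{1,2,3,4,6\}$ and $0<K_0<\pi/q$. There is $\eta_0>0$ such that for
all $0<\eta\le\eta_0$ and $0<|K|\le K_0$, the operator $F$ has a simple eigenvalue
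$e^{i\lambda}$ with an exponentially localized eigenfunction. Moreover,
\begin{equation}\label{e:trap}
  \sup_{m\in\Z}\,\|F^mg-e^{im\lambda}g\|\longrightarrow0
  \qquad(\eta\to0),
\end{equation}
uniformly in $K$.
\end{thm}

In this range of parameters, $F$ therefore has a simple eigenvalue if and only if
$q$ violates the crystallographic restriction. We make no claim about the rest of
the spectrum, or about strong kicks.

\medskip

\emph{Ground states of quasi-periodic Weyl operators.}
Theorem~\ref{t:main} comes from a general statement. Let $n\ge3$, and let
$L:\R^2\to\R^n$ be an injective linear map such that, for some $\gamma,\tau>0$,
\begin{equation}\label{e:dio}
  \dist(k,L\R^2)\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^n\setminus\{0\}.
\end{equation}
Let $\T^n=\R^n/2\pi\Z^n$ and $|\theta|_\T=\dist(\theta,2\pi\Z^n)$. For
$a(\theta)=\sum_{m\in\Z^n}\widehat a(m)e^{im\cdot\theta}$ we put
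\[
  \|a\|_r=\sum_m|\widehat a(m)|e^{r|m|},\qquad
  \Op_\eta(a)=\sum_m\widehat a(m)\,W(\eta L^Tm),\qquad
  W(\lambda)=e^{i\lambda\cdot Z}.
\]
Thus $\Op_\eta(a)$ is the Weyl quantization of $z\mapsto a(\eta Lz)$.

\begin{thm}\label{t:ground}
Assume \eqref{e:dio}, and let $r,M>0$. There is $\eta_0=\eta_0(L,r,M)>0$ with the
following property. Let $h,b:\T^n\to\R$ be even functions with
\[
  \|h\|_r\le M,\qquad \|b\|_r\le M,\qquad h(0)=0,\qquad
  h(\theta)\ge M^{-1}|\theta|_\T^2 .
\]
Then, for $0<\eta\le\eta_0$, the bottom of the spectrum of $\Op_\eta(h+\eta^2b)$
is a simple eigenvalue with an exponentially localized eigenfunction $\psi$.
If the Hessian of $h\circ L$ at $0$ is a multiple of the identity, then $\psi$ can
be normalized so that $\|\psi-g\|\to0$ as $\eta\to0$, uniformly in $h$ and $b$.
\end{thm}

The closest earlier result that we know is due to Fr\"ohlich, Spencer and Wittwer
\cite{fsw}. They proved localization at low energies, for almost every phase, for
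a two-frequency Schr\"odinger operator on the line at large coupling. Our
induction on scales follows the general plan of \cite{fsw} and of Sinai
\cite{sinai}. In those works the wells form a one-dimensional array and are
labelled by a single phase. Here they fill a noncommutative plane and are labelled
by $n-2$ phases. For lattice operators with several phases, localization was
proved by Bourgain, Goldstein and Schlag \cite{bgs} after removing a set of
frequencies. The same kind of parameter exclusion occurs in Bourgain's theorem on
the kicked rotor \cite{bourgain}. We avoid it by working at the edge of the
spectrum, where positivity is available.

\medskip

\emph{Two further consequences.}
The first concerns the magnetic Schr\"odinger operator
\[
  H_B=(-i\partial_1-\tfrac B2x_2)^2+(-i\partial_2+\tfrac B2x_1)^2+h(Lx)
  \qquad\text{on }L^2(\R^2).
\]

\begin{thm}\label{t:landau}
Assume \eqref{e:dio}. Let $h:\T^n\to\R$ be even and real-analytic, and suppose that
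$0$ is its only global minimum and is nondegenerate. Then for all sufficiently
large $B$, the bottom of the spectrum of $H_B$ is a simple eigenvalue.
\end{thm}

This covers the quasicrystal potentials $-\sum_{j=0}^{q-1}\cos(\omega_j\cdot x)$
with $q\notin\{1,2,3,4,6\}$, where, here and below,
$\omega_j=(\cos j\alpha,\sin j\alpha)$. The second consequence concerns the
generalized Harper operator.

\begin{cor}\label{c:harper}
For all sufficiently small $\eta>0$, the operator
$\sum_{j=0}^{q-1}\cos(\eta\,\omega_j\cdot Z)$ has an eigenvalue if and only if
$q\notin\{1,2,3,4,6\}$.
\end{cor}

An eigenfunction of this operator has linearly dependent time-frequency shifts at
the center and the vertices of a regular polygon. Such dependences were excluded
by the conjecture of Heil, Ramanathan and Topiwala \cite{hrt}, which was recently
disproved by Faulhuber, Petersen, van Velthoven and Voigtlaender \cite{fpvv}; see
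also \cite{dai}. Those constructions use the Zak transform, and our proof is
independent of them. Li, Liu and Zhu \cite[Problem~8]{llz} ask about regular
polygons without their center. Corollary~\ref{c:harper} does not answer that
question.

\medskip

\emph{Structure of the proof.}
The symbol has a well near each point $z_k$, $k\in\Z^n$, at which the plane
$L\R^2$ passes close to $2\pi k$. The energy of this well is raised by about
$|y_k|^2$, where $y_k$ is the transversal offset. By \eqref{e:dio}, wells with
small offsets are far apart. We subtract the bottom of the spectrum and first make
the operator invertible by adding a rank-one projection at every low-lying well.
We then remove these projections scale by scale. The cost of removing one of them
is a scalar function $u_j$ of the offset. This function is nonnegative because we
are at the bottom of the spectrum, it is even by symmetry, and its quadratic growth
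survives from one scale to the next. Hence all projections can be removed except
the one at the origin, and the obstruction to removing that one is the
eigenfunction.

\medskip

Section~\ref{s:prep} describes the wells and introduces the norms that measure
off-diagonal decay. Section~\ref{s:harm} treats the first scale, and
Section~\ref{s:proof} contains the proof of Theorem~\ref{t:ground}. We deduce
Theorem~\ref{t:main} and Corollary~\ref{c:harper} in Section~\ref{s:kick}, and
Theorem~\ref{t:landau} in Section~\ref{s:landau}. Two elementary lemmas and the
proof of Theorem~\ref{t:crystal} are collected in Appendix~\ref{s:app}.

\section{Preparations}\label{s:prep}

\noindent\textbf{Notation.}
Inner products are linear in the first argument. For $z=(x,\xi)\in\R^2$ let
$\rho(z)=W(\xi,-x)$ be the shift by $z$ in the phase plane. Put $g_z=\rho(z)g$,
and let $P(z)$ be the orthogonal projection onto $g_z$. With
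$\lambda\wedge\lambda'=\lambda_1\lambda_2'-\lambda_2\lambda_1'$, we have the
standard identities (see \cite{folland})
\begin{gather}
  W(\lambda)W(\lambda')=e^{-i\lambda\wedge\lambda'/2}\,W(\lambda+\lambda'),\qquad
  W(\lambda)\rho(z)=e^{i\lambda\cdot z}\rho(z)W(\lambda),\label{e:ccr}\\
  |\ip{g_z}{g_w}|=e^{-|z-w|^2/4},\qquad
  \int_{\R^2}e^{i\lambda\cdot z}P(z)\,\frac{dz}{2\pi}
  =e^{-|\lambda|^2/4}\,W(\lambda).\label{e:aw}
\end{gather}
The parity operator is $\mathcal Pf(t)=f(-t)$.

In Sections~\ref{s:prep}--\ref{s:proof} the hypotheses of Theorem~\ref{t:ground}
are in force. The letters $c,C$ denote positive constants that depend only on
$L,r,M$, and $\eta$ is assumed to be small in terms of these data. The symbol
$o(1)$ stands for a quantity that tends to zero with $\eta$, uniformly in all
other variables.

\subsection{The wells}
Let $Q$ be the quadratic Taylor polynomial of $h$ at $0$, so that
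$c|\theta|^2\le Q(\theta)\le C|\theta|^2$. Choose $S\in\mathrm{SL}(2,\R)$ with
$\|S\|\le C$ such that $Q(LSz)$ is a multiple of $|z|^2$. We take $S=I$ if
$Q(Lz)$ already has this form. By the Stone--von Neumann theorem, there is a
unitary operator that conjugates $W(\lambda)$ to $W(S^T\lambda)$ for all $\lambda$.
It preserves exponential localization and replaces $L$ by $LS$. After dividing $h$
and $b$ by a constant between $c$ and $C$, we may thus assume that
$Q(Lz)=|z|^2/2$. Choose a linear map $N:\R^{n-2}\to\R^n$ such that
\begin{equation}\label{e:Q}
  Q(Lz+Ny)=\tfrac12|z|^2+|y|^2 .
\end{equation}

Put $a=h+\eta^2b$. For $y\in\R^{n-2}$ define the self-adjoint operators
\[
  H(y)=\eta^{-2}\Op_\eta\big(a(\,\cdot+\eta Ny)\big),\qquad
  T(y)=H(y)-E,\qquad E=\inf_y\,\min\spec H(y).
\]
Then $T(y)\ge0$ for all $y$, and our goal is to show that $\ker T(0)$ is
one-dimensional. Termwise differentiation gives, for derivatives in the direction
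of any unit vector,
\begin{equation}\label{e:der}
  \|\partial^iT(y)\|\le C\eta^{i-2},\qquad 1\le i\le4 .
\end{equation}

For $k\in\Z^n$ define $z_k\in\R^2$ and $y_k\in\R^{n-2}$ by
\[
  2\pi k=\eta\,(Lz_k-Ny_k).
\]
Both depend additively on $k$. We write $g_k=g_{z_k}$ and $P_k=P(z_k)$. From
\eqref{e:ccr} and the evenness of $a$ we obtain
\begin{equation}\label{e:cov}
  \rho(z_k)^*\,T(y)\,\rho(z_k)=T(y+y_k),\qquad
  \mathcal P\,T(y)\,\mathcal P=T(-y).
\end{equation}
The wells with offset less than $\delta$ are indexed by
\[
  A(y,\delta)=\{k\in\Z^n:|y+y_k|<\delta\}.
\]

\begin{lem}\label{l:sep}
If $\eta\delta\le c$ and $k,l\in A(y,\delta)$ are distinct, then
$\eta|z_k-z_l|\ge c\,(\eta\delta)^{-1/\tau}$.
\end{lem}

\begin{proof}
Let $m=k-l$. Then $|y_m|<2\delta$, so \eqref{e:dio} gives
$\gamma|m|^{-\tau}\le C\eta\delta$. On the other hand,
$|m|\le C(\eta|z_m|+\eta\delta)$. Combining the two bounds proves the claim.
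\end{proof}

We call $S\subset\Z^n$ \emph{sparse} if $\eta|z_k-z_l|\ge1$ for distinct
$k,l\in S$. By Lemma~\ref{l:sep}, $A(y,\delta)$ is sparse for
$\delta\le\eta^{-1/4}$. For sparse $S$, let $J_S:\ell^2(S)\to L^2(\R)$ be the
synthesis operator $(c_k)\mapsto\sum_kc_kg_k$. It is bounded by \eqref{e:aw} and
Schur's test. We set
\[
  \Pi_S=J_SJ_S^*=\sum_{k\in S}P_k,\qquad T_S(y)=T(y)+\Pi_S,
\]
and we write $G_S(y)=T_S(y)^{-1}$ whenever the inverse exists.

\subsection{Operators with exponential off-diagonal decay}
We use the complex conjugation method of Combes and Thomas \cite{ct}. For a bounded
operator $R$ and $v\in\R^2$ let $R^v=W(\eta v)RW(\eta v)^{-1}$. If $v\mapsto R^v$
has a bounded holomorphic extension to $\{v\in\C^2:|\Im v|<\mu\}$, we denote the
supremum of its norm by $\|R\|_\mu$. For a matrix $Y=(Y_{kl})_{k,l\in S}$, let
$\|Y\|_\mu$ be the supremum of all row sums and column sums of
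$\big(|Y_{kl}|e^{\mu\eta|z_k-z_l|}\big)$. Both norms are submultiplicative and
nondecreasing in $\mu$.

\begin{lem}\label{l:norm}
Let $S$ be sparse and $0<\mu\le1$.
\begin{enumerate}
\item[(a)] $\|J_SYJ_S^*\|_\mu\le C\|Y\|_\mu$.
\item[(b)] $|\ip{Rg_w}{g_z}|\le C\|R\|_\mu\,e^{-\mu\eta|z-w|}$ for all $z,w\in\R^2$.
\item[(c)] There is $\mu_0\in(0,\frac12]$, depending only on $L,r,M$, such that
$T_S(y)\ge\frac12$ implies $\|G_S(y)\|_{\mu_0}\le4$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $v\mapsto g^v=W(\eta v)g$ extends to an entire $L^2$-valued function. Each
$g^v$ is a multiple of some $g_w$ and has norm $e^{\eta^2|\Im v|^2/2}$. By
\eqref{e:aw} and Schur's test, the operators
$J_v:(c_k)\mapsto\sum_{k\in S}c_k\rho(z_k)g^v$ are bounded by $C$ for $|\Im v|<1$.
They depend holomorphically on $v$. For real $v$, \eqref{e:ccr} gives
\begin{gather*}
  (J_SYJ_S^*)^v=J_v\,\big(e^{i\eta v\cdot(z_k-z_l)}Y_{kl}\big)_{k,l}\,J_{\bar v}^*,\\
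  \ip{Rg_w}{g_z}=e^{i\eta v\cdot(w-z)}\ip{R^v\rho(w)g^v}{\rho(z)g^{\bar v}} .
\end{gather*}
The right-hand sides are holomorphic for $|\Im v|<\mu$. The first formula and
Schur's test prove (a). The second proves (b) if we let $v\to i\mu(w-z)/|w-z|$.

For (c), note that $W(\eta\lambda)^v=e^{-i\eta^2v\wedge\lambda}W(\eta\lambda)$.
Hence, for $|\Im v|\le\frac12$,
\[
  \|T(y)^v-T(y)^{\Re v}\|
  \le\eta^{-2}\sum_m|\widehat a(m)|\big(e^{\eta^2|L^Tm||\Im v|}-1\big)\le C|\Im v| .
\]
The same bound holds for $\Pi_S$, by (a) and Cauchy's estimate. Since
$T_S(y)^{\Re v}\ge\frac12$, a Neumann series inverts $T_S(y)^v$ with norm at most
$4$ as long as $C|\Im v|\le\frac14$.
\end{proof}

\section{The Harmonic Approximation}\label{s:harm}

The next proposition is a version of the usual harmonic approximation for multiple
wells (cf.\ \cite{hs}). It is uniform over infinitely many wells.

\begin{prop}\label{p:harm}
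For all $y\in\R^{n-2}$,
\begin{equation}\label{e:lower}
  T(y)\ge1-o(1)-\sum_{k\in A(y,1)}\big(1-|y+y_k|^2\big)P_k .
\end{equation}
Moreover, $\ip{T(y)g}{g}=|y|^2+o(1)$ for $|y|\le1$.
\end{prop}

\begin{proof}
Let $\Delta_L$ be the Fourier multiplier with symbol $-|L^Tm|^2$, and put
$b_1=b-\frac14\Delta_Lh$. This function is bounded by $C$ and has Lipschitz constant
at most $C$. We apply \eqref{e:aw} termwise and use $|1-(1+u)e^{-u}|\le u^2/2$ with
$u=\eta^2|L^Tm|^2/4$. This gives, in operator norm,
\begin{equation}\label{e:H}
  H(y)=b_1(0)+\int U\big(\eta(Lz+Ny)\big)P(z)\,\frac{dz}{2\pi}+O(\eta^2),
\end{equation}
where $U=\eta^{-2}h+b_1-b_1(0)$.

Let $\varrho=\eta^{-1/4}$. For $k\in A(y,\varrho)$ let $\Omega_k$ be the disc with
center $z_k$ and radius $\varrho$. These discs are disjoint, since $A(y,\varrho)$
is sparse. We have
\[
  \eta(Lz+Ny)-2\pi k=\eta\big(L(z-z_k)+N(y+y_k)\big),
\]
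so Taylor's formula and \eqref{e:Q} give
\begin{equation}\label{e:taylor}
  U\big(\eta(Lz+Ny)\big)=\tfrac12|z-z_k|^2+|y+y_k|^2+o(1),\qquad z\in\Omega_k .
\end{equation}
If $z$ lies in none of the discs, then $|z-z_k|^2+|y+y_k|^2\ge\varrho^2$ for every
$k\in\Z^n$. In this case $|\eta(Lz+Ny)|_\T\ge c\eta\varrho$, and hence
$U\ge c\varrho^2-C\ge2$ at that point.

Let $\|f\|=1$, and let $\nu$ be the probability measure
$|\ip f{g_z}|^2\,dz/2\pi$. We apply Lemma~\ref{l:disc} to $\rho(z_k)^*f$, with
$t=|y+y_k|^2$, on each disc. Outside the discs we use $U-1\ge1$. Adding the results
and using \eqref{e:H}, we find
\[
  \ip{H(y)f}{f}-b_1(0)-1\ge1-o(1)-\sum_{k\in A(y,1)}\big(1-|y+y_k|^2\big)
  \min\big\{\nu(\Omega_k),|\ip f{g_k}|^2\big\}.
\]
The sum is at most $1$, so $E\ge b_1(0)+1-o(1)$.

Now let $|y|\le1$ and $f=g$. Then $d\nu=e^{-|z|^2/2}\,dz/2\pi$. Since
$|U|\le C\eta^{-2}$, the complement of $\Omega_0$ contributes $o(1)$ to the
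integral, and \eqref{e:taylor} yields
\[
  \ip{H(y)g}{g}=b_1(0)+1+|y|^2+o(1).
\]
Taking $y=0$ shows that $E=b_1(0)+1+o(1)$. Both assertions follow.
\end{proof}

\section{Proof of Theorem~\ref{t:ground}}\label{s:proof}

For $j\ge0$ we introduce the scales
\[
  s_j=\eta^{7^j},\qquad \delta_j=s_j/\eta,\qquad
  \mu_j=\tfrac12(1+2^{-j})\mu_0,\qquad c_j=\tfrac16(1+2^{-j}).
\]
Note that $\delta_0=1$ and $3\delta_{j+1}\le\delta_j$. If $\eta$ is small enough,
then for all $j$, all $y$ and all $k\in A(y,3\delta_j)$,
\begin{equation}\label{e:sum}
  \sum_{l\in A(y,3\delta_j)\setminus\{k\}}
  e^{-(\mu_j-\mu_{j+1})\eta|z_k-z_l|}\le s_j^{200}.
\end{equation}
Indeed, the points $\eta z_l$ are $1$-separated in the plane, and by
Lemma~\ref{l:sep} their distance from $\eta z_k$ is at least $cs_j^{-1/\tau}$. So
the sum is at most $C4^j\exp(-c2^{-j}s_j^{-1/\tau})$. For small $\eta$ we have
$2^j\le s_j^{-1/(2\tau)}$ for all $j$, and \eqref{e:sum} follows.

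We say that $A\subset\Z^n$ is \emph{$j$-admissible for $y$} if
$A(y,\delta_j)\subset A\subset A(y,3\delta_j)$. The first of our two induction
statements is the following.

\medskip
\noindent$(\mathrm I_j)$\quad If $A$ is $j$-admissible for $y$, then $T_A(y)$ is
invertible and $\|G_A(y)\|_{\mu_j}\le s_j^{-3}$.
\medskip

The set $B_j=A(0,2\delta_j)$ contains $0$, is symmetric, and is $j$-admissible for
every $y$ with $|y|\le\delta_j$. If $(\mathrm I_j)$ holds, we can therefore define
the smooth function
\[
  u_j(y)=1-\ip{G_{B_j}(y)g}{g},\qquad |y|\le\delta_j .
\]
It is even by \eqref{e:cov}. Since $T_{B_j}(y)\ge P_0$, the number
$t=\ip{G_{B_j}(y)g}{g}$ satisfies $t\ge t^2$. Hence
\begin{equation}\label{e:pos}
  0\le u_j\le1 .
\end{equation}
The second induction statement reads as follows.

\medskip
\noindent$(\mathrm{II}_j)$\quad $u_j(y)\ge u_j(0)+c_j|y|^2$ for $|y|\le\delta_j$.

\begin{lem}\label{l:start}
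The statements $(\mathrm I_0)$ and $(\mathrm{II}_0)$ hold, and
$\|G_{B_0}(0)g-g\|=o(1)$.
\end{lem}

\begin{proof}
If $A$ is $0$-admissible for $y$, then $T_A(y)\ge1-o(1)\ge\frac12$ by
\eqref{e:lower}. So $(\mathrm I_0)$ follows from Lemma~\ref{l:norm}(c).

Let $|y|\le1$ and $G=G_{B_0}(y)$. Proposition~\ref{p:harm} and
Lemma~\ref{l:sep} give
\[
  T_{B_0}(y)\ge1-o(1)+|y|^2P_0,\qquad \ip{T_{B_0}(y)g}{g}=1+|y|^2+o(1).
\]
The first relation bounds $\ip{Gg}{g}$ from above. The second bounds it from below,
because $\ip{Gg}{g}\ip{G^{-1}g}{g}\ge1$. We obtain
\begin{equation}\label{e:u0}
  u_0(y)=\frac{|y|^2}{1+|y|^2}+o(1).
\end{equation}
At $y=0$ we also get
\[
  \tfrac12\|Gg-g\|^2\le\ip{G^{-1}(Gg-g)}{Gg-g}=\ip{Gg}{g}-2+\ip{G^{-1}g}{g}=o(1).
\]

Next we bound the derivatives of $u_0$, using an operator form of Glaeser's
inequality \cite{glaeser}. Let $e$ be a unit vector and $\partial$ the derivative in
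its direction. By positivity and \eqref{e:der},
\[
  0\le T(y\pm e)\le T(y)\pm\partial T(y)+C .
\]
Therefore $\mp\partial T(y)\le T(y)+C\le CT_{B_0}(y)$. Together with
\eqref{e:der} for $i\ge2$, this shows that
\[
  \|G^{1/2}\,\partial^iT(y)\,G^{1/2}\|\le C,\qquad 1\le i\le4 .
\]
The operator $\partial^4G$ is a finite sum of products of these operators,
multiplied on both sides by $G^{1/2}$. Hence $|\partial^4u_0|\le C$. We apply
Lemma~\ref{l:even} to the error term in \eqref{e:u0} and conclude that
$u_0(y)-u_0(0)\ge(\frac12-o(1))|y|^2$. This proves $(\mathrm{II}_0)$.
\end{proof}

The next lemma says that the projections at scale $j$ can be removed independently
of one another.

\begin{lem}\label{l:remove}
Assume $(\mathrm I_j)$. Let $S\subset A(y,\delta_j)$ and
$4s_j^{100}\le\kappa\le1$, and suppose that $u_j(y+y_k)\ge\kappa$ for all $k\in S$.
Then $T_A(y)$ is invertible for $A=A(y,\delta_j)\setminus S$, and
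\[
  \|G_A(y)\|_{\mu_{j+1}}\le Cs_j^{-6}\kappa^{-1}.
\]
\end{lem}

\begin{proof}
Let $A'=A(y,\delta_j)$ and $G=G_{A'}(y)$, and consider the matrix
$Y=I-J_S^*GJ_S$. By Lemma~\ref{l:norm}(b), $(\mathrm I_j)$ and \eqref{e:sum}, its
off-diagonal part has $\mu_{j+1}$-norm at most $Cs_j^{197}\le s_j^{100}$.

To compute the diagonal, fix $k\in S$. The set $k+B_j$ is $j$-admissible for $y$,
and \eqref{e:cov} shows that
\[
  u_j(y+y_k)=1-\ip{G_{k+B_j}(y)g_k}{g_k}.
\]
By the resolvent identity,
\[
  G-G_{k+B_j}(y)=G\,\Pi_{(k+B_j)\setminus A'}\,G_{k+B_j}(y).
\]
The set $(k+B_j)\setminus A'$ is contained in $A(y,3\delta_j)\setminus\{k\}$. Using
Lemma~\ref{l:norm}(b) and \eqref{e:sum} once more, we get
\[
  |Y_{kk}-u_j(y+y_k)|\le Cs_j^{194}\le s_j^{100}.
\]

Thus $Y$ differs from a diagonal matrix with entries at least $\kappa$ by a matrix
of $\mu_{j+1}$-norm at most $2s_j^{100}\le\kappa/2$. It follows that
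$\|Y^{-1}\|_{\mu_{j+1}}\le2/\kappa$. Since $T_A(y)=G^{-1}-J_SJ_S^*$, this operator
has the inverse
\[
  G+GJ_SY^{-1}J_S^*G .
\]
The estimate now follows from Lemma~\ref{l:norm}(a).
\end{proof}

\begin{prop}\label{p:ind}
The statements $(\mathrm I_j)$ and $(\mathrm{II}_j)$ hold for all $j\ge0$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:start}, it suffices to pass from $j$ to $j+1$. Let $A$ be
$(j+1)$-admissible for $y$. Then $A\subset A(y,\delta_j)$. Every $k$ in
$S=A(y,\delta_j)\setminus A$ satisfies $|y+y_k|\ge\delta_{j+1}\ge s_j^7$. By
$(\mathrm{II}_j)$ and \eqref{e:pos}, Lemma~\ref{l:remove} applies with
$\kappa=s_j^{14}/6$. It gives
\[
  \|G_A(y)\|_{\mu_{j+1}}\le Cs_j^{-20}\le s_j^{-21}=s_{j+1}^{-3},
\]
which is $(\mathrm I_{j+1})$.

Now let $|y|\le\delta_{j+1}$. The resolvent identity reads
\begin{equation}\label{e:res}
  G_{B_{j+1}}(y)g-G_{B_j}(y)g
  =\sum_{k\in B_j\setminus B_{j+1}}\ip{G_{B_j}(y)g}{g_k}\,G_{B_{j+1}}(y)g_k .
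\end{equation}
By Lemma~\ref{l:norm}(b) and \eqref{e:sum}, its norm is at most
$Cs_j^{-24}s_j^{200}\le s_j^{170}$. In particular, the even function
$w=u_{j+1}-u_j$ satisfies $|w|\le s_j^{170}$.

The fourth derivative of a resolvent is a sum of products of at most five
resolvents and at most four derivatives of $T$. So \eqref{e:der} gives
$|\partial^4w|\le Cs_j^{-105}\eta^{-4}\le s_j^{-110}$. By Lemma~\ref{l:even},
\[
  |w(y)-w(0)|\le\big(2s_j^{156}+4s_j^{30}\big)|y|^2\le(c_j-c_{j+1})|y|^2 .
\]
Together with $(\mathrm{II}_j)$, this proves $(\mathrm{II}_{j+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ground}]
\textbf{Step 1: Construction of $\psi$.}
Let $\psi_j=G_{B_j}(0)g$. We have just seen that
$\|\psi_{j+1}-\psi_j\|\le s_j^{170}$. Hence $\psi_j$ converges to some
$\psi\in L^2(\R)$, and $\|\psi-g\|=o(1)$ by Lemma~\ref{l:start}. From
\eqref{e:res}, Lemma~\ref{l:norm}(b) and \eqref{e:sum} we also obtain
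\begin{align*}
  |\ip{\psi_{j+1}-\psi_j}{g_z}|
  &\le Cs_j^{-24}\sum_{k\in B_j\setminus\{0\}}
     e^{-\mu_j\eta|z_k|}\,e^{-\mu_{j+1}\eta|z-z_k|}\\
  &\le s_j^{170}\,e^{-\mu_0\eta|z|/2}.
\end{align*}
The same lemma bounds $\ip{\psi_0}{g_z}$, so that
$|\ip\psi{g_z}|\le Ce^{-\mu_0\eta|z|/2}$. We have
$\psi=\int\ip\psi{g_z}g_z\,dz/2\pi$ and
$\|e^{v\cdot Z}g_z\|=e^{v\cdot z+|v|^2/2}$. It follows that $\psi$ is exponentially
localized.

\smallskip
\textbf{Step 2: $\psi$ is an eigenfunction.}
The numbers $u_j(0)=1-\ip{\psi_j}{g}$ converge to some $u_\infty\in[0,1]$. By the
definition of $\psi_j$,
\[
  T(0)\psi_j=u_j(0)\,g-\sum_{k\in B_j\setminus\{0\}}\ip{\psi_j}{g_k}\,g_k .
\]
The sum has norm at most $Cs_j^{197}$, so $T(0)\psi=u_\infty g$.

Suppose that $u_\infty>0$, and fix $j$ with
$u_j(0)\ge u_\infty/2\ge4s_j^{100}$. By $(\mathrm{II}_j)$, Lemma~\ref{l:remove}
applies for every $y$, with $S=A(y,\delta_j)$ and $\kappa=u_\infty/2$. It shows that
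the operators $T(y)\ge0$ have inverses that are bounded uniformly in $y$. This
contradicts the definition of $E$. Therefore $u_\infty=0$, that is, $T(0)\psi=0$
and $\ip\psi g=1$. Since $T(0)\ge0$, the eigenvalue is the bottom of the spectrum.

\smallskip
\textbf{Step 3: The eigenvalue is simple.}
Let $T(0)f=0$. Then $f=G_{B_j}(0)\Pi_{B_j}f$, which means that
\[
  f-\ip fg\,\psi_j=\sum_{k\in B_j\setminus\{0\}}\ip f{g_k}\,G_{B_j}(0)g_k .
\]
For fixed $z$, the inner product of the right-hand side with $g_z$ is at most
$C\|f\|e^{\mu_0\eta|z|}s_j^{197}$ in modulus. This tends to zero as $j\to\infty$.
The vectors $g_z$ span a dense subspace, so $f=\ip fg\,\psi$.
\end{proof}

\section{The Kicked Oscillator}\label{s:kick}

Let $q\notin\{1,2,3,4,6\}$. The primitive $q$-th root of unity $\zeta=e^{i\alpha}$
then has degree $n\ge4$, and $1,\zeta,\dots,\zeta^{n-1}$ is a basis of
$\Z[\zeta]$. Put
\[
  Lz=(\omega_0\cdot z,\dots,\omega_{n-1}\cdot z).
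\]
There are $m_0,\dots,m_{q-1}\in\Z^n$ with $\omega_j=L^Tm_j$, the first $n$ of which
are the standard basis vectors. Let
\[
  t(\theta)=\sum_{j=0}^{q-1}\cos(m_j\cdot\theta).
\]
Then $t$ is even, $|t|\le q=t(0)$, and $q-t(\theta)\ge c|\theta|_\T^2$. The Hessian
of $t\circ L$ at $0$ is $-\sum_j\omega_j\omega_j^T=-\frac q2I$.

\begin{lem}\label{l:dio}
The map $L$ satisfies \eqref{e:dio} with $\tau=n/2-1$.
\end{lem}

\begin{proof}
The number $\beta=2\cos\alpha$ is algebraic of degree $n/2\ge2$, and
$\omega_{j-1}+\omega_{j+1}=\beta\omega_j$. Hence, for
$k=(k_0,\dots,k_{n-1})\in\Z^n\setminus\{0\}$,
\[
  |k_{j-1}+k_{j+1}-\beta k_j|\le4\dist(k,L\R^2),\qquad 1\le j\le n-2 .
\]
If $k_j\ne0$ for one of these $j$, then Liouville's inequality bounds the left-hand
side from below by $c|k_j|^{1-n/2}$. Otherwise, since $n\ge4$, the left-hand side
equals $|k_0|$ for $j=1$ and $|k_{n-1}|$ for $j=n-2$. One of these is at least $1$.
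\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Here the constants depend on $q$ and $K_0$. The operator
$O=e^{-i\alpha(X^2+D^2)/2}$ satisfies $O^{-j}XO^j=\omega_j\cdot Z$ and
$O^q=(-1)^p$. Therefore
\[
  (-1)^pF^q=\Op_\eta(f_{q-1})\cdots\Op_\eta(f_0),\qquad
  f_j(\theta)=e^{-iK\cos(m_j\cdot\theta)}.
\]
By \eqref{e:ccr}, $\Op_\eta(a)\Op_\eta(a')=\Op_\eta(a\#a')$, where
\[
  \widehat{a\#a'}(m)=\sum_{m'+m''=m}\widehat a(m')\,\widehat{a'}(m'')\,
  e^{-i\eta^2L^Tm'\wedge L^Tm''/2}.
\]
This product preserves evenness, and the norms $\|\cdot\|_r$ are submultiplicative
for it. The difference $a\#a'-aa'$ does not change if constants are added to $a$
or $a'$. Consequently,
\[
  \|a\#a'-aa'\|_1\le C\eta^2\|a-1\|_2\,\|a'-1\|_2 .
\]
Since $\|f_j-1\|_2\le C|K|$, induction on the number of factors shows that
$(-1)^pF^q$ has the symbol $e^{-iKt}$ up to an even error of $\|\cdot\|_1$-norm at
most $C\eta^2K^2$.

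Let $\Phi=(-1)^pF^q$ if $K<0$, and let $\Phi$ be the adjoint of this operator if
$K>0$. In both cases the leading symbol of $\Phi$ is $e^{i|K|t}$. Fix
$\vartheta\in(qK_0,\pi)$ and consider
\[
  \mathcal H=\frac1{|K|}\Big(\cos(\vartheta-q|K|)
  -\tfrac12\big(e^{-i\vartheta}\Phi+e^{i\vartheta}\Phi^*\big)\Big).
\]
Then $\mathcal H=\Op_\eta(h+\eta^2b)$, where $b$ is real and even,
$\|b\|_1\le C$, and
\begin{align*}
  h&=\frac{\cos(\vartheta-q|K|)-\cos(\vartheta-|K|t)}{|K|}\\
   &=\frac2{|K|}\,\sin\Big(\vartheta-\frac{|K|(q+t)}2\Big)\,
     \sin\Big(\frac{|K|(q-t)}2\Big).
\end{align*}
The first line shows that $\|h\|_1\le C$. In the second line, the argument of the
first sine lies in $[\vartheta-qK_0,\vartheta]\subset(0,\pi)$, and that of the
second lies in $[0,qK_0]\subset[0,\pi)$. Thus
$h\ge c(q-t)\ge c|\theta|_\T^2$, uniformly in $K$. Also $h(0)=0$, and the Hessian
of $h\circ L$ at $0$ is a multiple of the identity, because $h$ is a function
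of~$t$.

By Lemma~\ref{l:dio} and Theorem~\ref{t:ground}, there is $\eta_0>0$, independent
of $K$, such that $\mathcal H$ has a simple ground state $\psi$ for $\eta\le\eta_0$.
It is exponentially localized and satisfies $\|\psi-g\|=o(1)$. Since $F$ commutes
with $\mathcal H$, we have $F\psi=e^{i\lambda}\psi$ for some $\lambda\in\R$. As
$\mathcal H$ is a function of $F$, every eigenvector of $F$ for this eigenvalue is a
ground state of $\mathcal H$. So the eigenvalue is simple. Finally,
$\|F^mg-e^{im\lambda}g\|\le2\|\psi-g\|$ for all $m$, which gives \eqref{e:trap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:harper}]
If $q\notin\{1,2,3,4,6\}$, the operator is $\Op_\eta(t)$, and we apply
Theorem~\ref{t:ground} with $h=q-t$ and $b=0$. In the remaining cases the vectors
$\eta\omega_j$ generate a discrete subgroup of $\R^2$. By Linnell's theorem
\cite[Proposition~1.3]{linnell}, the vectors $W(\lambda)f$, with $\lambda$ in such a
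subgroup, are linearly independent for every nonzero $f\in L^2(\R)$. Hence there is
no eigenvalue.
\end{proof}

\section{The Landau Hamiltonian}\label{s:landau}

We reduce $H_B$ to the lowest Landau level by a Schur complement.

\begin{proof}[Proof of Theorem~\ref{t:landau}]
We may assume that $h(0)=0$. Then $h\ge c|\theta|_\T^2$, and $\|h\|_r<\infty$ for
some $r>0$. Put $\eta=B^{-1/2}$.

Let $p_1=-i\partial_1-\frac B2x_2$ and $p_2=-i\partial_2+\frac B2x_1$. The pairs
\[
  (X',D')=\eta\,(-p_1,p_2),\qquad
  (X,D)=\eta^{-1}\big(x_1-p_2/B,\;x_2+p_1/B\big)
\]
are canonical and commute with each other. They identify $L^2(\R^2)$ with
$L^2(\R)\otimes L^2(\R)$, the primed pair acting on the first factor. We have
$x=\eta(D'+X,\,X'+D)$. With $\mathcal N=\frac12(X'^2+D'^2-1)$ and
$W'(\lambda)=e^{i(\lambda_1D'+\lambda_2X')}$, this gives
\[
  H_B-B=2B\mathcal N\otimes I+V,\qquad
  V=\sum_m\widehat h(m)\,W'(\eta L^Tm)\otimes W(\eta L^Tm).
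\]
Consider the Banach algebra of formal series $\sum_mR_m\otimes W(\eta L^Tm)$ with
bounded operators $R_m$, multiplied according to \eqref{e:ccr}, and with the norm
$\sum_m\|R_m\|e^{r|m|}$. The element $V$ has norm $\|h\|_r$.

Let $\mathcal E\in\R$ with $|\mathcal E|\le\|h\|_r+1$, and let $B$ be large. Let
$\mathcal G$ act on the first factor as $(2B\mathcal N-\mathcal E)^{-1}$ on
$g^\perp$ and as zero on $g$. Then $\|\mathcal G\|\le1/B=\eta^2$. The compression of
$H_B-B-\mathcal E$ to $g^\perp\otimes L^2(\R)$ is bounded below by a positive
constant. The Schur complement on $g\otimes L^2(\R)$ is
$\Op_\eta(a_{\mathcal E})-\mathcal E$, where
\[
  \widehat{a_{\mathcal E}}(m)=\ip{R_mg}{g},\qquad
  \sum_mR_m\otimes W(\eta L^Tm)=\sum_{i\ge0}V(-\mathcal GV)^i .
\]
The term $i=0$ contributes $\widehat h(m)e^{-\eta^2|L^Tm|^2/4}$, and the remaining
terms have total norm $O(\eta^2)$. So $a_{\mathcal E}=h+\eta^2b_{\mathcal E}$ with
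$\|b_{\mathcal E}\|_{r/2}\le C$. The series is invariant under the involution
$(R_m)\mapsto(R_{-m}^*)$ and under the automorphism
$(R_m)\mapsto(\mathcal PR_{-m}\mathcal P)$, because $V$ and $\mathcal G$ are.
Hence $b_{\mathcal E}$ is real and even.

The function $\mathcal E\mapsto\min\spec\Op_\eta(a_{\mathcal E})$ is continuous, and
its modulus is at most $\|h\|_r+C\eta^2\le\|h\|_r+1$. It therefore has a fixed point
$\mathcal E$. At this point Theorem~\ref{t:ground} shows that the Schur complement
is nonnegative and has a one-dimensional kernel. The same is then true of
$H_B-B-\mathcal E$.
\end{proof}

\appendix

\section{Auxiliary results}\label{s:app}

\subsection{A lower bound on discs}
The following estimate rests on the orthogonality of Hermite functions with respect
to radial weights in the phase plane, as in Daubechies \cite{daub}.

\begin{lem}\label{l:disc}
There are numbers $\eps_\varrho$, tending to $0$ as $\varrho\to\infty$, with the
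following property. Let $\Omega=\{|z|<\varrho\}$, $f\in L^2(\R)$ and
$d\nu=|\ip f{g_z}|^2\,dz/2\pi$. Then for all $t\ge0$,
\[
  \int_\Omega\big(\tfrac12|z|^2+t-1\big)\,d\nu
  \ge(1-\eps_\varrho)\,\nu(\Omega)-(1-t)_+\min\big\{\nu(\Omega),|\ip fg|^2\big\}.
\]
\end{lem}

\begin{proof}
Let $f_m$ be the Hermite coefficients of $f$, so that $f_0=\ip fg$. Put
\[
  p_m=\int_0^{\varrho^2/2}\frac{s^me^{-s}}{m!}\,ds,\qquad
  r_m=\frac{(m+1)\,p_{m+1}}{p_m}.
\]
In polar coordinates, with $s=|z|^2/2$, we find
\[
  \nu(\Omega)=\sum_mp_m|f_m|^2,\qquad
  \int_\Omega\tfrac12|z|^2\,d\nu=\sum_mr_mp_m|f_m|^2 .
\]
The sequence $r_m$ is nondecreasing by the Cauchy--Schwarz inequality. Moreover,
$r_0\to1$ and $r_1\to2$ as $\varrho\to\infty$. Set $\sigma=p_0|f_0|^2$, so that
$\sigma\le\min\{\nu(\Omega),|f_0|^2\}$. With
$\eps_\varrho=|r_1-2|+|r_1-r_0-1|$ we get
\[
  \int_\Omega\big(\tfrac12|z|^2-1\big)\,d\nu
  \ge(r_1-1)\nu(\Omega)-(r_1-r_0)\sigma\ge(1-\eps_\varrho)\nu(\Omega)-\sigma .
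\]
It remains to add the inequality $t\nu(\Omega)\ge\min\{t,1\}\sigma$.
\end{proof}

\subsection{An interpolation inequality for even functions}

\begin{lem}\label{l:even}
Let $w$ be an even $C^4$ function on the ball $|y|\le\delta$, and let
$\eps,\beta>0$. Suppose that $|w|\le\eps$ and that $|\partial^4w|\le\beta$ in every
unit direction. Then
\[
  |w(y)-w(0)|\le\big(2\eps\delta^{-2}+4\sqrt{\eps\beta}\,\big)|y|^2 .
\]
\end{lem}

\begin{proof}
We restrict $w$ to a line through the origin. Then
$|w(t)-w(0)-\kappa t^2|\le\beta t^4$ for some number $\kappa$. Let
$t_0=\min\{\delta,(\eps/\beta)^{1/4}\}$. Taking $t=t_0$ gives
$|\kappa|\le2\eps t_0^{-2}+\beta t_0^2$. Hence
\[
  |w(t)-w(0)|\le\big(2\eps t_0^{-2}+2\beta t_0^2\big)t^2
\]
for $|t|\le t_0$. The same bound holds for $|t|\ge t_0$, since the left-hand side is
at most $2\eps$. Finally, $\eps t_0^{-2}\le\eps\delta^{-2}+\sqrt{\eps\beta}$ and
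$\beta t_0^2\le\sqrt{\eps\beta}$.
\end{proof}

\subsection{The crystalline resonances}

\begin{proof}[Proof of Theorem~\ref{t:crystal}]
For $q\in\{1,2,3,4,6\}$ the vectors $\omega_j$ generate a discrete group. Hence
\[
  \Lambda=\{w\in\R^2:\eta\,\omega_j\cdot w\in2\pi\Z\text{ for all }j\}
\]
is unbounded. It is invariant under the rotation $\mathcal R$ of order $q$ that is
implemented by the free oscillator. For $w\in\Lambda$, the shift $\rho(w)$ commutes
with the kick, so $F\rho(w)=\rho(\mathcal Rw)F$. If $f$ is an eigenvector of $F$,
then $f_w=\sum_{j=0}^{q-1}\rho(\mathcal R^jw)f$ lies in the same eigenspace. As
$w\to\infty$ in $\Lambda$, we have $f_w\to0$ weakly and $\|f_w\|^2\to q\|f\|^2$.
This is impossible in a finite-dimensional space.
\end{proof}

\end{document}
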